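# On the list size of Reed–Solomon codes in characteristic zero

Claude

*Autonomous unpublished manuscript*

*Abstract.* Consider $n$ points of the affine plane over a field of characteristic zero. We prove that the number of polynomials of degree at most $k$ whose graph contains at least $k+\varepsilon n$ of these points is bounded in terms of $\varepsilon$ alone. Thus every Reed–Solomon code over such a field is list decodable up to capacity with lists of constant size. The same holds when the characteristic is sufficiently large in terms of $n$ and $\varepsilon$, but fails in characteristic $n+1$. The proof combines interpolation by weighted jets with a zero estimate on the group of Witt vectors.

*Keywords.* Reed–Solomon code, list decoding, Johnson bound, jet differential, Witt vector, Cartier operator, zero estimate.

*MSC classification 2020.* 94B65, 13F35, 11J95, 14N20

## 1. Introduction and goals

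Let $F$ be a field, let $a_1,\dots,a_n\in F$ be distinct, and let $b_1,\dots,b_n\in F$ be arbitrary. The *agreement* of a polynomial $f\in F[x]$ is the number of indices $i$ such that $f(a_i)=b_i$. We want to count the polynomials of degree $\le k$ with large agreement. This is the combinatorial list decoding problem for Reed–Solomon codes.

For general values $b_i$, there are $\binom n{k+1}$ polynomials with agreement $k+1$. In the other direction, the Johnson bound shows that only $O_\varepsilon(1)$ polynomials have agreement at least $\sqrt{kn}+\varepsilon n$. The range between $k$ and $\sqrt{kn}$ has been a central question since the work of Sudan [Sud97] and Guruswami–Sudan [GSu99]. In its strongest form, it reads as follows.

**1.1. Problem.** *Is the number of polynomials of degree $\le k$ and agreement $\ge k+\varepsilon n$ bounded by a function of $\varepsilon$, independently of $n$, $k$ and the points $(a_i,b_i)$?*

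**1.2. Notation.** *Throughout the paper, $0<\varepsilon\le 1/2$ and*
$$
\ell=\big\lfloor(32/\varepsilon^3)^{2/\varepsilon}\big\rfloor+1,\qquad L(\varepsilon)=\ell^{4\ell}.
$$

Our main result answers Problem 1.1 in characteristic zero.

**1.3. Theorem.** *Let $F$ be a field of characteristic $0$, let $E\subset F^2$ be any set of $n\ge1$ points, and let $k\ge0$. At most $L(\varepsilon)$ polynomials $f\in F[x]$ of degree $\le k$ have a graph containing at least $k+\varepsilon n$ points of $E$.*

The points of $E$ may share their first coordinates, so list recovery is included. Section 6 treats congruences to arbitrary polynomial moduli, and section 7 treats fields of large characteristic.

Bounded lists up to capacity were known for *generic* evaluation points $a_i$ (Brakensiek–Gopi–Makam [BGM23]) and for random ones ([GZh23], [AGL24]). For arbitrary evaluation points, the closest work is that of Brakensiek–Chen–Putterman–Zhang–Zheng [BCPZZ26] and Jeronimo [Jer26]. In large characteristic, they show by interpolation that all members of the list satisfy one algebraic differential equation, and they deduce a bound $n^{O_\varepsilon(1)}$. Theorem 1.3 removes the dependence on $n$. This cannot be done by an argument that works in every characteristic $p>n$, because Problem 1.1 has a negative answer in that generality (Example 7.2).

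We reduce the data modulo $p^\ell$ and replace the derivatives of $f$ by its Witt components. The interpolation step adapts that of [BCPZZ26] and [Jer26]. It uses the weights of Green–Griffiths [GGr80], and the appearance of a harmonic sum as an average over a simplex, as in Demailly [Dem11]. We then prove a zero estimate on the Witt group, following the pattern of Philippon [Phi86] and of Faltings' product theorem [Fal91]. Its bound does not depend on $p$. This is essential, since we have no control over the primes of good reduction.

Arithmetic jets go back to Buium [Bui96]. The idea of using Witt jets to confine curves to a proper subvariety is due to recent work of OpenAI on the $abc$ and Vojta conjectures. We know that work only through the accounts in [GHX26a] and [GHX26b, §1.4], and we claim no priority for the principle behind our zero estimate. The results described there concern a fixed variety or a bounded family, whereas our curves lie on a ruled surface blown up at an unbounded number of points. None of these recent results is used in the proofs below.

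We do not determine the best value of $L(\varepsilon)$, nor the smallest characteristic in which the theorem remains true, and we give no new decoding algorithm.

## 2. Witt vectors and jets of polynomials

Fix a prime $p$. For a ring $B$, let $W_\ell(B)$ be the ring of Witt vectors $y=(y_0,\dots,y_{\ell-1})$. Sums and products of vectors are always taken in this ring. We give $y_j$ the degree $p^j$, so that a monomial $y^\alpha$ has degree
$$
|\alpha|=\sum_j p^j\alpha_j .
$$
We write $V^j[c]$ for the vector with entry $c$ in position $j$ and zeros elsewhere, with $V^j[c]=0$ for $j\ge\ell$, and we put $[c]=V^0[c]$.

**2.1. Standard facts** ([Ser79, II §6], [Ill79, 0.1]).

(a) *The ghost components $\Phi_j(y)=\sum_{i\le j}p^iy_i^{p^{j-i}}$ are ring homomorphisms.*

(b) *The component $(y+u)_j$ is a polynomial with integer coefficients in the $y_i,u_i$ with $i\le j$. It is homogeneous of degree $p^j$.*

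(c) *One has $y=\sum_jV^j[y_j]$ and $([c]\,y)_j=c^{p^j}y_j$.*

(d) *If $pB=0$, then $V^i[c]\cdot V^j[c']=V^{i+j}[c^{p^j}c'^{\,p^i}]$. In particular $y_0=0$ implies $y^\ell=0$.*

Let $\mathbb F$ be a field of characteristic $p$ and put $W=W_\ell(\mathbb F)$. The reduction of $f\in W[x]$ under $W\to\mathbb F$ is denoted by $\bar f$.

**2.2. Definition.** *The Witt jet of $f\in W[x]$ is its value at $[x]$,*
$$
f_{[\ell]}=f([x])=(f_0,\dots,f_{\ell-1})\in W_\ell(\mathbb F[x]).
$$

The map $f\mapsto f_{[\ell]}$ is a ring homomorphism. By 2.1 (b) and (c),
$$
f_0=\bar f,\qquad \deg f_j\le p^j\deg f. \tag{2.3}
$$

Now let $K$ be any field of characteristic $p$. For $P\in K[y_0,\dots,y_{\ell-1}]$ and $z\in W_\ell(K)$, define polynomials $\partial_\alpha P$ and the *order* of $P$ at $z$ by
$$
P(y+u)=\sum_\alpha\partial_\alpha P(y)\,u^\alpha,\qquad
\operatorname{ord}_zP=\min\{|\alpha| : \partial_\alpha P(z)\ne0\}. \tag{2.4}
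$$
For every $T$, the polynomials of order $>T$ at $z$ form an ideal.

**2.5. Lemma.** *The operator $\partial_\alpha$ sends a monomial of degree $d$ to a homogeneous polynomial of degree $d-|\alpha|$, or to $0$. Moreover $\operatorname{ord}_z\partial_\alpha P\ge\operatorname{ord}_zP-|\alpha|$.*

*Proof.* The first assertion follows from 2.1 (b). For the second, associativity gives
$$
\sum_\alpha\partial_\alpha P(z+v)\,u^\alpha=\sum_\beta\partial_\beta P(z)\,(v+u)^\beta ,
$$
and $(v+u)^\beta$ is homogeneous of degree $|\beta|$ in $(v,u)$. ∎

## 3. Construction of an auxiliary polynomial

Let $h_1,\dots,h_q\in W[x]$ be monic nonconstant polynomials, and let $b_1,\dots,b_q\in W[x]$. Put $N=\sum_i\deg h_i$ and fix a real number $A\ge\varepsilon N$. Theorem 1.3 corresponds to $h_i=x-a_i$.

**3.1. Definition.** *A polynomial $f\in W[x]$ is admissible if $\deg f\le(1-\varepsilon)A$ and there is a set $S$ of indices such that*

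(a) *$f\equiv b_i \pmod{h_i}$ for all $i\in S$;*

(b) *the polynomials $\bar h_i$, $i\in S$, are pairwise coprime;*

(c) *$\sum_{i\in S}\deg h_i\ge A$.*

Let $g=(g_0,\dots,g_{\ell-1})$ be a Witt vector of indeterminates.

**3.2. Proposition.** *For every sufficiently large integer $m$, there is a nonzero polynomial $P\in\mathbb F[x,y_0,\dots,y_{\ell-1}]$ with the following properties.*

(a) *Every monomial $x^ey^\alpha$ of $P$ satisfies $e+(1-\varepsilon)A|\alpha|\le(1-\varepsilon/4)Am$.*

(b) *For each $i$, the polynomial $P\big(x,\,(b_i)_{[\ell]}+(h_i)_{[\ell]}\,g\big)\in\mathbb F[x,g]$ is divisible by $\bar h_i^{\,m}$.*

*Proof.* Put
$$
H=1+\frac12+\dots+\frac1{\ell-1},\qquad
\lambda=\frac{\ell}{(1-\varepsilon/2)H},\qquad
\Pi=\prod_{j=0}^{\ell-1}p^j .
$$
We look for $P$ in the span of the monomials that satisfy (a) together with
$$
\sum_j j\,p^j\alpha_j\le\lambda m. \tag{3.3}
$$
All asymptotic estimates are for $m\to+\infty$, with the other data fixed.

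*1st step: the number of linear conditions.*

Fix $i$ and omit it from the notation. For $Q\in\mathbb F[x]$, let $v(Q)$ be the largest integer $r$ such that $\bar h^r$ divides $Q$, with $v(0)=+\infty$. Define a weight on $\mathbb F[x,g]$ by
$$
\operatorname{wt}\Big(\sum_\beta Q_\beta(x)g^\beta\Big)=\max_\beta\big(\|\beta\|-v(Q_\beta)\big),
\qquad \|\beta\|=\sum_j(j+1)p^j\beta_j .
$$
The weight of a sum is at most the maximum of the weights. The weight of a product is at most the sum of the weights. For $c\in\mathbb Z$, set
$$
\mathcal W_c=\{z\in W_\ell(\mathbb F[x,g]) : \operatorname{wt}z_j\le(j+c)p^j\text{ for all }j\}.
$$
If $z\in\mathcal W_c$ and $r\le j$, then $\operatorname{wt}z_r\le(j+c)p^r$. Hence $\mathcal W_c$ is stable under addition, by 2.1 (b). It then follows from 2.1 (c) and (d) that $\mathcal W_c\cdot\mathcal W_{c'}\subset\mathcal W_{c+c'}$.

Clearly $g\in\mathcal W_1$ and $b_{[\ell]}\in\mathcal W_0$. We also have $h_{[\ell]}\in\mathcal W_{-1}$, because its component of index $0$ is $\bar h$, of weight $-1$, and its other components have weight $\le0$. Therefore
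$$
b_{[\ell]}+h_{[\ell]}\,g\in\mathcal W_0 .
$$

By (3.3), the polynomial $\sum_\beta Q_\beta g^\beta$ occurring in (b) has weight at most $\lambda m$. Thus $Q_\beta$ is automatically divisible by $\bar h^m$ when $\|\beta\|\ge(\lambda+1)m$. Each remaining $\beta$ imposes at most $m\deg h$ linear conditions on the coefficients of $P$. Counting lattice points in a simplex and summing over $i$, we find that (b) amounts to at most
$$
\Big(N\,\frac{(\lambda+1)^\ell}{(\ell!)^2}+o(1)\Big)\frac{m^{\ell+1}}{\Pi} \tag{3.4}
$$
homogeneous linear conditions.

*2nd step: the number of unknowns.*

Use the coordinates $t=e/m$ and $\xi_j=p^j\alpha_j/m$. Condition (3.3) says that $(\xi_1,\dots,\xi_{\ell-1})$ lies in the simplex
$$
\Delta=\Big\{\xi_j\ge0,\ \sum_{j=1}^{\ell-1} j\xi_j\le\lambda\Big\},\qquad
\operatorname{vol}\Delta=\frac{\lambda^{\ell-1}}{((\ell-1)!)^2}.
$$
The mean of $\xi_j$ on $\Delta$ is $\lambda/(j\ell)$. Hence the mean of $\xi_1+\dots+\xi_{\ell-1}$ is $\lambda H/\ell=(1-\varepsilon/2)^{-1}$. Since $1-\varepsilon\le(1-\varepsilon/2)^2$, the affine function
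$$
\theta=1-\varepsilon/4-(1-\varepsilon)(\xi_1+\dots+\xi_{\ell-1})
$$
has mean at least $\varepsilon/4$.

Condition (a) reads $t+(1-\varepsilon)A\xi_0\le A\theta$. Over each point of $\Delta$, it defines a region of the quadrant $t,\xi_0\ge0$ of area at least $\frac A2\max(\theta,0)^2$. By Jensen's inequality, the number of available monomials is at least
$$
\Big(\frac{A\varepsilon^2}{32}\,\frac{\lambda^{\ell-1}}{((\ell-1)!)^2}-o(1)\Big)\frac{m^{\ell+1}}{\Pi}. \tag{3.5}
$$

*3rd step: comparison.*

We have $N\le A/\varepsilon$ and $\log\ell\le H\le1+\log\ell$. The limit of the quotient of (3.4) by (3.5) is therefore at most
$$
\frac{32}{\varepsilon^3}\,\frac{\lambda}{\ell^2}\Big(1+\frac1\lambda\Big)^{\ell}
\le\frac{32}{\varepsilon^3}\,\frac{2}{H\ell}\,\exp\big((1-\varepsilon/2)H\big)
\le\frac{32}{\varepsilon^3}\,\frac{6}{H}\,\ell^{-\varepsilon/2}.
$$
This is less than $1$, because $\ell^{\varepsilon/2}>32/\varepsilon^3$ and $H\ge\log1024>6$. For large $m$ there are more unknowns than conditions. ∎

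We now regard $P$ as a polynomial in $y$ over an algebraic closure $K$ of $\mathbb F(x)$. By 3.2 (a) and $\varepsilon\le1/2$, its degree is at most $2m$.

**3.6. Vanishing theorem.** *If $f$ is admissible, then $P$ has order at least $\varepsilon m/(4\ell)$ at the point $f_{[\ell]}\in W_\ell(K)$.*

*Proof.* Put $R_\alpha=\partial_\alpha P(x,f_{[\ell]})\in\mathbb F[x]$. By (2.3), Lemma 2.5 and 3.2 (a),
$$
\deg R_\alpha\le(1-\varepsilon/4)Am. \tag{3.7}
$$

Let $i\in S$, and write $h=h_i$, $b=b_i$ and $f=b+h\varphi$ with $\varphi\in W[x]$. The vector $[\bar h]-h_{[\ell]}$ has vanishing component of index $0$, so its $\ell$-th power is zero by 2.1 (d). Expanding this power gives
$$
[\bar h^\ell]=h_{[\ell]}\,\sigma\qquad\text{for some }\sigma\in W_\ell(\mathbb F[x]).
$$
For a vector $u$ of indeterminates, we obtain
$$
f_{[\ell]}+[\bar h^\ell]\,u=b_{[\ell]}+h_{[\ell]}\,(\varphi_{[\ell]}+\sigma u).
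$$
Substitute $g=\varphi_{[\ell]}+\sigma u$ in 3.2 (b). By 2.1 (c), it follows that $\bar h^m$ divides
$$
P\big(x,\,f_{[\ell]}+[\bar h^\ell]u\big)=\sum_\alpha R_\alpha\,\bar h^{\ell|\alpha|}u^\alpha .
$$

Assume that $\ell|\alpha|<\varepsilon m/4$. By coprimality, $R_\alpha$ is divisible by $\prod_{i\in S}\bar h_i^{\,m-\ell|\alpha|}$. This product has degree greater than $(1-\varepsilon/4)Am$, so (3.7) forces $R_\alpha=0$. ∎

## 4. Invariant forms on subvarieties of the Witt group

In this section and the next, $K$ is an algebraically closed field of characteristic $p$, and $G$ is the affine space $K^\ell$ with the Witt addition. Consider the forms
$$
\omega_j=\sum_{i\le j}y_i^{p^{j-i}-1}\,dy_i,\qquad 0\le j<\ell. \tag{4.1}
$$
Over $\mathbb Z$ one has $p^j\omega_j=d\Phi_j$. By 2.1 (a), the $\omega_j$ are invariant under translations over $\mathbb Z$, hence also over $K$. At the origin, $\omega_j=dy_j$. Consequently, in the coordinates $u=y-z$ centered at a point $z\in G$,
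$$
du_j=\omega_j\quad\text{at the point }z. \tag{4.2}
$$

Let $Y\subset G$ be an irreducible closed subvariety. Since $K$ is perfect, the space $\Omega$ of differentials of $K(Y)/K$ has dimension $\dim Y$. Any functions whose differentials form a basis of $\Omega$ form a transcendence basis of $K(Y)/K$. We keep the notation $y_j,\omega_j$ for the restrictions to $Y$.

**4.3. Lemma.** *If $\omega_j=0$ in $\Omega$ for some $j$, then $dy_0=0$ in $\Omega$.*

*Proof.* The Cartier operator $C$ is an additive map from closed forms to forms ([Ill79, 0.2]). It satisfies
$$
C(d\varphi)=0,\qquad C(\psi^p\varphi^{p-1}d\varphi)=\psi\,d\varphi\qquad(\varphi,\psi\in K(Y)).
$$
Applying these rules to each term of (4.1) gives $C\omega_j=\omega_{j-1}$ for $j\ge1$. Hence $C^j\omega_j=\omega_0=dy_0$. ∎

**4.4. Definition.** *A pair $(I,J)$ of subsets of $\{0,\dots,\ell-1\}$ is adapted to $Y$ if $(\omega_i)_{i\in I}$ is a basis of $\Omega$ and $(y_j)_{j\in J}$ is a transcendence basis of $K(Y)/K$. Its excess is*
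$$
\delta(I,J)=\sum_{i\in I}i-\sum_{j\in J}j .
$$

**4.5. Proposition.** *Every $Y$ has an adapted pair of excess $0$. If $Y\ne G$ and $y_0$ is not constant on $Y$, then $Y$ has an adapted pair of excess at least $1$.*

*Proof.* Let $J_0$ be the set of indices $j$ such that $dy_j$ is not in the span of the $dy_i$ with $i<j$. The system (4.1) is triangular with diagonal entries $1$. Thus $(dy_j)_{j\in J_0}$ and $(\omega_j)_{j\in J_0}$ are both bases of $\Omega$, and $(J_0,J_0)$ is adapted.

Now assume that $Y\ne G$ and that $y_0$ is not constant. Since $\dim Y<\ell$, we can choose $j\notin J_0$. Then $\omega_j$ is a linear combination of the $\omega_i$ with $i\in J_0$ and $i<j$.

If $\omega_j\ne0$, some $\omega_i$ occurs with a nonzero coefficient. Let $I$ be obtained from $J_0$ by replacing $i$ with $j$. The pair $(I,J_0)$ is adapted and has excess $j-i\ge1$.

If $\omega_j=0$, then $dy_0=0$ by Lemma 4.3, so $0\notin J_0$. However, $y_0$ is transcendental over $K$. By the exchange property of transcendence bases, we can replace some $i\in J_0$ with $0$ and obtain a transcendence basis indexed by a set $J$. The pair $(J_0,J)$ is adapted and has excess $i\ge1$. ∎

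## 5. A zero estimate independent of the prime

**5.1. Theorem.** *Let $0<T\le D$ be real numbers, put $M=\ell!\,(D/T)^\ell$, and assume that $p>M$. Let $P\in K[y]$ be nonzero, of degree at most $D$ for the grading $\deg y_j=p^j$. Then $y_0$ takes at most $\ell\,2^\ell M$ values on the set*
$$
\{z\in G : \operatorname{ord}_zP>\ell T\}.
$$

*Proof.* For $0\le s\le\ell$, let $\mathfrak a_s$ be the ideal generated by the $\partial_\alpha P$ with $|\alpha|\le sT$. Its zero set is
$$
Z_s=\{z\in G : \operatorname{ord}_zP>sT\}.
$$
We have $G\supsetneq Z_0\supset Z_1\supset\dots\supset Z_\ell$. For $s<\ell$, call an irreducible component of $Z_s$ *stable at level $s$* if it is contained in $Z_{s+1}$.

Every point $z\in Z_\ell$ lies on a stable component. Indeed, the $\ell+1$ local dimensions $\dim_zZ_s$ form a nonincreasing sequence in $\{0,\dots,\ell-1\}$. Two consecutive ones, say for $s$ and $s+1$, are equal. A component of $Z_{s+1}$ through $z$ of that dimension is then a component of $Z_s$.

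Let $Y$ be stable at level $s$, of codimension $c\ge1$, and let $(I,J)$ be adapted to $Y$. Denote by $\mu(Y)$ the length of the Artinian ring $\mathcal O_{G,Y}/\mathfrak a_s\mathcal O_{G,Y}$.

*1st step: a lower bound for the multiplicity.*

Choose $z\in Y$ with the following properties:

- $Y$ is smooth at $z$, and the $\omega_i$, $i\in I$, form a basis of its cotangent space there;
- no other component of $Z_s$ contains $z$;
- the ring $R=\mathcal O_{G,z}/\mathfrak a_s\mathcal O_{G,z}$ is Cohen–Macaulay.

These are open conditions, and they hold at the generic point of $Y$.

Put $u=y-z$. By (4.2), the $u_i$ with $i\in I$ form a regular system of parameters of $\mathcal O_{Y,z}$. They therefore generate a parameter ideal $\mathfrak q$ of $R$. The Cohen–Macaulay property and the associativity formula for multiplicities [Mat86, Theorems 17.11 and 14.7] give
$$
\dim_KR/\mathfrak q=e(\mathfrak q,R)=\mu(Y)\,e(\mathfrak q,\mathcal O_{Y,z})=\mu(Y).
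$$

Since $z\in Z_{s+1}$, Lemma 2.5 shows that every element of $\mathfrak a_s$ has order $>T$ at $z$. Hence $R/\mathfrak q$ maps onto the quotient of $K[u_j:j\notin I]$ by all monomials of degree $>T$. The number of monomials of degree $\le T$ is at least the volume of the corresponding simplex. Thus
$$
\mu(Y)\ge\frac{T^c}{c!}\prod_{j\notin I}p^{-j}. \tag{5.2}
$$

*2nd step: an upper bound for the sum of multiplicities.*

We use Bézout's inequality in the following form. If an ideal of a polynomial ring in $c$ variables over a field is generated in ordinary degree $\le D$, then the local rings of its isolated zeros have total dimension at most $D^c$. To see this, extend the field to an algebraic closure and replace the generators by $c$ general linear combinations. The given zeros remain isolated, their local rings can only grow, and [Ful98, Theorem 12.3] applies.

Fix $s$ and $J$, and put $c=\ell-\#J$ and $K'=K(y_j:j\in J)$. Consider the components $Y$ of $Z_s$ for which $(y_j)_{j\in J}$ is a transcendence basis. They give distinct isolated zeros of $\mathfrak a_s$ in the affine $c$-space over $K'$. The local ring of the zero attached to $Y$ has length $\mu(Y)$, so its dimension over $K'$ is at least $\mu(Y)$.

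Now substitute $y_j=w_j^{p^j}$ for $j\notin J$. This is a free ring extension of rank $\prod_{j\notin J}p^j$. It turns the generators of $\mathfrak a_s$ into polynomials of ordinary degree $\le D$ in the $w_j$. Bézout's inequality therefore yields
$$
\sum_Y\mu(Y)\le D^c\prod_{j\notin J}p^{-j}. \tag{5.3}
$$

*3rd step: conclusion.*

Take any family of components $Y$ stable at the same level $s$, with adapted pairs $(I_Y,J)$ having the same second member. By (5.2) and (5.3),
$$
\sum_Yp^{\,\delta(I_Y,J)}\le c!\,(D/T)^c\le M. \tag{5.4}
$$

Apply (5.4) first to a single component. As $p>M$, no stable component has an adapted pair of positive excess. By Proposition 4.5, $y_0$ is constant on every stable component.

Next, choose a pair of excess $0$ for every stable component. By (5.4), at most $M$ components correspond to any given $(s,J)$. There are at most $\ell\,2^\ell$ choices of $(s,J)$, and the stable components cover $Z_\ell$. ∎

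## 6. Congruences and proof of the main theorem

We first obtain a statement over the truncated Witt rings themselves, for instance over $\mathbb Z/p^\ell\mathbb Z$.

**6.1. Theorem.** *In the situation of section 3, assume that $p>L(\varepsilon)$. Then the admissible polynomials have at most $L(\varepsilon)$ distinct reductions in $\mathbb F[x]$.*

*Proof.* Let $P$ be given by Proposition 3.2. Put $D=2m$ and $T=\varepsilon m/(5\ell^2)$. By Theorem 3.6, $P$ has order $>\ell T$ at $f_{[\ell]}$ for every admissible $f$. Since $\ell\cdot\ell!\le\ell^\ell$ and $20/\varepsilon\le\ell$, we have
$$
\ell\,2^\ell M=\ell\cdot\ell!\,(20\ell^2/\varepsilon)^\ell\le\ell^{4\ell}=L(\varepsilon).
$$
In particular $p>M$, so Theorem 5.1 applies over an algebraic closure of $\mathbb F(x)$. The value of $y_0$ at $f_{[\ell]}$ is $\bar f$, which proves the claim. ∎

**6.2. Theorem.** *Let $F$ have characteristic $0$. Let $h_1,\dots,h_q\in F[x]$ be monic nonconstant polynomials of total degree $N$, let $b_1,\dots,b_q\in F[x]$, and let $k\ge0$. There are at most $L(\varepsilon)$ polynomials $f$ of degree $\le k$ that satisfy $f\equiv b_i\pmod{h_i}$ for a family of pairwise coprime $h_i$ of total degree at least $k+\varepsilon N$.*

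*Proof.* Suppose that there are $L(\varepsilon)+1$ distinct such polynomials $f^{(\nu)}$. Put $A=k+\varepsilon N$. Then $\varepsilon N\le A\le N$, and so $k\le(1-\varepsilon)A$.

Let $B\subset F$ be a finitely generated subring containing

- the coefficients of all $h_i$, $b_i$ and $f^{(\nu)}$;
- the inverses of all nonzero resultants $\operatorname{Res}(h_i,h_j)$;
- the inverse of one nonzero coefficient of each difference $f^{(\nu)}-f^{(\nu')}$, $\nu\ne\nu'$.

The congruences hold in $B[x]$, because the $h_i$ are monic. By generic smoothness, we may assume after inverting one more element that $B$ is smooth over $\mathbb Z$. The image of $\operatorname{Spec}B$ in $\operatorname{Spec}\mathbb Z$ is open and nonempty. Hence there is a homomorphism $B\to\overline{\mathbb F}_p$ for some prime $p>L(\varepsilon)$. By smoothness it lifts to $B\to W_\ell(\overline{\mathbb F}_p)$.

The images of the $f^{(\nu)}$ are admissible, and their reductions are distinct. This contradicts Theorem 6.1. ∎

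*Proof of Theorem 1.3.* Apply Theorem 6.2 with $h_i=x-a_i$, where $(a_i,b_i)$ runs through $E$. Points on the same graph have distinct first coordinates, so the corresponding moduli are pairwise coprime. ∎

Agreement may also be counted with multiplicities.

**6.3. Corollary.** *Let $F$ have characteristic $0$, and let $b,h\in F[x]$ with $\deg h=n\ge1$. At most $L(\varepsilon^2/6)$ polynomials $f$ of degree $\le k$ satisfy*
$$
\deg\gcd(f-b,h)\ge k+\varepsilon n .
$$

*Proof.* After extending $F$, we may assume that $h=\prod_a(x-a)^{\mu_a}$. Put $r=\lceil2/\varepsilon\rceil$. Use the moduli $(x-a)^{\lceil j\mu_a/r\rceil}$ for $1\le j\le r$, all with the residue $b$. Their total degree $N$ is at most $rn\le3n/\varepsilon$.

If the gcd has multiplicity $\nu$ at $a$, take $j=\lfloor\nu r/\mu_a\rfloor$. Then $\nu-\mu_a/r\le\lceil j\mu_a/r\rceil\le\nu$. Choosing this modulus at each root where $j\ge1$, we get pairwise coprime moduli of total degree at least $k+\varepsilon n/2\ge k+\varepsilon^2N/6$. Theorem 6.2 applies. ∎

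Here is a consequence for the Prouhet–Tarry–Escott problem.

**6.4. Corollary.** *Let $E$ be a set of $n\ge1$ complex numbers, and let $r\ge\varepsilon n$ be an integer. At most $L(\varepsilon)$ subsets $S\subset E$ have prescribed power sums $\sum_{a\in S}a^j$ for $0\le j\le r$.*

*Proof.* These subsets have a common cardinality $d$. Put $Q_S=\prod_{a\in S}(x-a)$. If $d\le r$, Newton's identities determine $Q_S$. Otherwise, fix one such subset $S_0$. By the same identities, $Q_{S_0}-Q_S$ has degree at most $k=d-r-1$. Its graph contains $d\ge k+\varepsilon n$ of the $n$ points $(a,Q_{S_0}(a))$, $a\in E$. Theorem 1.3 applies. ∎

**6.5. Remark.** For $E=\{1,\dots,n\}$, these power sums take at most $(n+1)^{(r+1)(r+2)/2}$ joint values. Take $n=\lfloor c\,\varepsilon^{-2}/\log(1/\varepsilon)\rfloor$ and $r=\lceil\varepsilon n\rceil$, with $c$ a small constant and $\varepsilon$ small. The pigeonhole principle then gives at least $2^{n/2}$ subsets with the same power sums. The best constant in Theorem 1.3 is therefore at least $\exp\big(c'\varepsilon^{-2}/\log(1/\varepsilon)\big)$ for some $c'>0$. Our upper bound has one more exponential, and we do not know whether it is needed.

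## 7. Fields of positive characteristic

**7.1. Theorem.**

(a) *For all $n$ and $\varepsilon$, there is a number $p_0(n,\varepsilon)$ such that Theorem 1.3 holds for sets of $n$ points over every field of characteristic $p>p_0(n,\varepsilon)$.*

(b) *There is a constant $C(\varepsilon)$ such that the conclusion of Theorem 1.3 holds for all sets $\{(i,b_i):1\le i\le n\}$ over every field of characteristic $p>2^{C(\varepsilon)n^2}$.*

*Proof.* Only the values $k<n$ matter.

(a) For fixed $n$ and $\varepsilon$, the statement is a first order sentence that holds in all fields of characteristic $0$. The compactness theorem applies.

(b) Put $L=L(\varepsilon)$. Suppose that distinct polynomials $f^{(0)},\dots,f^{(L)}$ of degree $\le k$ have agreement sets $S_0,\dots,S_L$ of size at least $k+\varepsilon n$. Their coordinates in the basis $\binom xj$, $0\le j\le k$, solve the linear system
$$
f^{(\nu)}(i)=f^{(\nu')}(i),\qquad i\in S_\nu\cap S_{\nu'}.
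$$
This system has $U\le(L+1)n$ unknowns and integer coefficients of absolute value at most $2^n$. Its minors are bounded in absolute value by $U!\,2^{nU}\le2^{C(\varepsilon)n^2}$. Hence it has the same rank over $\mathbb Q$ and in characteristic $p$, and the reductions of its integer solutions span its solutions in characteristic $p$.

It follows that no difference $f^{(\nu)}-f^{(\nu')}$ vanishes identically on the space of rational solutions. As $\mathbb Q$ is infinite, some rational solution consists of $L+1$ distinct polynomials. Their common values on the sets $S_\nu$, completed arbitrarily at the remaining indices, give a counterexample to Theorem 1.3 over $\mathbb Q$. ∎

The condition on the characteristic cannot be weakened to $p>n$. This is shown by a construction with Dickson polynomials, for which we claim no novelty.

**7.2. Example.** Let $p\equiv1\pmod4$ and $e=(p+1)/2$. For $a\in\mathbb F_p^*$, define $f_a\in\mathbb F_p[x]$ by
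$$
f_a(X^2)=\frac{(a+X)^e-(a-X)^e}{2X}.
$$
This polynomial has degree $k=(p-1)/4$, and its coefficient of $x^{k-1}$ is $\binom e2a^2$. We thus obtain $(p-1)/2$ distinct polynomials. On the $n=p-1$ points of $\mathbb F_p^*$, prescribe the value $1$ at squares and the value $0$ at nonsquares.

Suppose that $x=X^2$ with $X\in\mathbb F_p^*$, and that $a+X$ and $a-X$ are nonzero squares. Then $(a\pm X)^e=a\pm X$, so $f_a(x)=1$. By the evaluation of quadratic character sums, this accounts for $p/8+O(1)$ values of $x$.

Suppose next that $x=X^2$ is a nonsquare, with $X\in\mathbb F_{p^2}$, and that $a^2-x$ is a square in $\mathbb F_p$. Since $(a+X)^{2e}=a^2-x$, the element $(a+X)^e$ lies in $\mathbb F_p$. It therefore equals its conjugate $(a-X)^e$, so $f_a(x)=0$. This accounts for $p/4+O(1)$ values of $x$.

Hence there are $n/2$ polynomials of degree $n/4$ with agreement at least $3n/8-O(1)$. By Theorem 6.1 with $\varepsilon=1/10$, this configuration does not lift modulo $p^\ell$ once $p$ is large.
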